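\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation and conventions}

\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\y}{\mathbf{y}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bb}{\mathbf{b}}
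\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Nodal intersections of two quadrics]{Rational points on nodal intersections\\ of two quadrics in six variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PP^5$ be any intersection of two quadrics over $\QQ$ whose only singularity is an ordinary double point. An asymptotic formula is established for the number of rational points of bounded height on $X$ that lie on no rational line, confirming the Manin--Peyre conjecture for these threefolds. The proof rests on an equidistribution theorem for the Kneser neighbours of a quaternary lattice that are indexed by the points of a curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two quadratic equations form one of the simplest Diophantine systems whose solutions cannot yet be counted throughout the range in which they ought to be plentiful. Let $X\subset\PP^{m-1}$ be a geometrically integral complete intersection of two quadrics over $\QQ$, which is not a cone. Suppose that $m\geq 6$ and that the singularities of $X$ are mild. Then Manin's conjecture \cite{FMT}, as refined by Peyre \cite{P1,P2} and by Batyrev and Tschinkel \cite{BT}, predicts that outside a thin set $X$ has asymptotically $cB^{m-4}$ rational points of height at most $B$, where $c$ is a product of local densities.

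Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CT} settled the existence of rational points for $m\geq 9$. The counting problem has mostly been approached through the circle method, beginning with Birch \cite{birch}. For non-singular $X$, Munshi \cite{M} treated $m\geq 11$. Li, Rydin Myerson and Vishe \cite{LMV} have reached $m\geq 10$, and $m\geq 9$ under the generalised Lindel\"of hypothesis. In the singular case, Browning and Munshi \cite{BM} obtained an asymptotic formula for $m\geq 9$ when $X$ has two singular points conjugate over $\QQ(i)$, and Arala \cite{A} allowed other imaginary quadratic fields for $m\geq 10$. Certain diagonal pairs with $m=8$ are handled in \cite{BM2}. At $m=8$ the expected main term meets the square-root barrier $B^{m/2}$. In fewer variables, the published results known to us concern surfaces, or else varieties with a large group of automorphisms, such as toric or spherical ones (see \cite{BBDG}, for example).

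In this paper we take $m=6$, which is the least value at which the above prediction applies. The main term then has order $B^2$, against a square-root barrier of $B^3$. We treat the general singular intersection, assuming only that the singular locus of $X$ is a single ordinary double point. As we will see in \S\ref{s:geom}, after a linear change of variables $X$ is defined by
\begin{equation}\label{eq:X}
Q_1(\y)=az^2,\qquad Q_2(\y)=zw,
\end{equation}
where $\y=(y_1,\dots,y_4)$. Here $a$ is a non-zero integer, $Q_1$ and $Q_2$ are quadratic forms with integer matrices, $Q_1$ is non-singular, and the curve $C\subset\PP^3$ given by $Q_1=Q_2=0$ is smooth.

For each place $v$ of $\QQ$ fix a norm $\|\cdot\|_v$ on $\QQ_v^6$. At a prime $p$ we take it to be the maximum norm for some basis, which is the standard basis for almost all $p$. Let $H=\prod_v\|\cdot\|_v$ be the resulting height on $\PP^5(\QQ)$. This includes the usual height in any system of coordinates. A line in $X$ defined over $\QQ$ has $\gg B^2$ points of height at most $B$. We therefore let $\cL$ be the set of rational points on such lines, and study
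$$
N(B)=\#\{x\in X(\QQ)\setminus\cL: H(x)\leq B\}.
$$
The set $\cL$ is thin, and it is empty if $C(\QQ)$ is empty.

The map $\bu\mapsto(\bu:1:Q_2(\bu))$ identifies the affine quadric $V$ given by $Q_1(\bu)=a$ with the open subset $z\neq 0$ of $X$. Put $H_v(\bu)=\|(\bu,1,Q_2(\bu))\|_v$, let $\mu_v$ be the Leray measure $\d\bu/\d Q_1$ on $V(\QQ_v)$, and set
\begin{equation}\label{eq:sigma}
\sigma_\infty=\int_{V(\RR)}\frac{\d\mu_\infty}{H_\infty^{2}},\qquad
\sigma_p=\Big(1-\frac1p\Big)\int_{V(\QQ_p)}\frac{\d\mu_p}{H_p^{2}}.
\end{equation}
The following is our main result.

\begin{theorem}\label{th1}
Let $X\subset\PP^5$ be a complete intersection of two quadrics over $\QQ$ whose singular locus is one ordinary double point. Then
$$
N(B)=cB^2+o(B^2),\qquad c=\frac12\,\sigma_\infty\prod_p\sigma_p,
$$
as $B\to\infty$. The product converges absolutely, and $c>0$ unless the singular point is the only real point of $X$.
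\end{theorem}

In \S\ref{s:dens} we check that $\sigma_\infty$ and $\sigma_p$ are the real density and the primitive $p$-adic densities of the system \eqref{eq:X}, so that $c$ is the predicted constant. We obtain no explicit error term. The singular point is essential to our argument, which says nothing about non-singular intersections in $\PP^5$.

As in the work of Browning and Munshi \cite{BM}, we begin by exchanging one of the equations for a congruence. Thus we count solutions of $Q_1(\y)=az^2$ for which $z\mid Q_2(\y)$. We do not go on to apply the circle method. Instead we note that $\y$ typically reduces to a point $\ell$ of $C$ modulo $z$, and that $\y/z$ then represents $a$ in the Kneser neighbour $\Lambda_\ell$ of $\ZZ^4$ attached to $\ell$ (see \cite{K} and \S\ref{s:prelim}). The neighbours attached to all the points of the surface $Q_1=0$ modulo $z$ are known to equidistribute, as in work of Clozel, Oh and Ullmo \cite{COU} and of Chenevier \cite{Ch}. There are about $z^2$ of these, but only about $z$ of them come from $C$. For a subset of this size even the Ramanujan conjecture gives no saving. The heart of the paper is the following result, in which $\Delta$ is the product of the bad primes, as defined in \S\ref{s:geom}.

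\begin{theorem}\label{th2}
Let $f$ be a continuous function of compact support on the space of lattices in $\RR^4$. Then the average of $f(\Lambda_\ell)$ over the points $\ell$ of $C$ modulo $n$, and its average over all points $\ell$ of the surface $Q_1=0$ modulo $n$, differ by $o(1)$ as $n\to\infty$ through a subset of relative density one in the square-free integers coprime to $\Delta$.
\end{theorem}

The closest earlier result seems to be the unipotent mixing theorem of Blomer and Michel \cite{BlM} (see also Assing \cite{As}). In our language it concerns a split form $Q_1$ and a plane section of the surface that varies with the modulus, and it is proved using shifted convolution sums. Our method is different, and it uses three prime factors $p<r<q$ of a typical $n$. A Diophantine argument shows that the neighbours at $r$ place the curve in many different positions modulo $q$. Distinct translates of $C$ meet in at most eight points, so these translates are spread evenly over the surface modulo $q$. This gives an upper bound of the correct order at every fixed level, which the spectral gap at $p$ converts into an asymptotic formula.

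Several of these ideas have precedents. Equidistribution was drawn from the many prime factors of a typical modulus by Hooley \cite{Ho}, and later by Kowalski and Soundararajan \cite{KS}. The Diophantine separation of Hecke translates is in the spirit of Bourgain and Lindenstrauss \cite{BL}, and our passage from a congruence modulo $q$ to one modulo $q^2$ goes back to Sarnak and Xue \cite{SX}. The division into three stages resembles the scheme of Bourgain and Gamburd \cite{BG}.

When $Q_1$ is isotropic there is a second difficulty, since $\Lambda_\ell$ may have a very short vector. This is how the lines on $X$ make themselves felt. We deal with it in \S\ref{s:cusp}, by switching to a complementary divisor.

\begin{notat}
We write $\la\cdot,\cdot\ra$ for the symmetric bilinear form with $\la\y,\y\ra=Q_1(\y)$, and the words isotropic and orthogonal refer to it. We write $|\cdot|$ for a multiple of the Euclidean norm on $\RR^4$ such that $|\la\bv,\bv'\ra|\leq|\bv||\bv'|$. The letters $p,q,r$ denote primes, and $\omega(n)$ is the number of primes dividing $n$. The small positive number $\ve$ may change from one occurrence to the next. Implied constants may depend on $X$, the height and $\ve$. Any further dependence will be pointed out.
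\end{notat}

\section{Auxiliary estimates}

\subsection{Geometry of $X$}\label{s:geom}

The singular point is rational, and we move it to $(0:\dots:0:1)$. Both forms are then linear in the last variable $w$. The two linear forms multiplying $w$ are dependent, and they are not both zero, since the point has multiplicity two. Hence the equations may be written $R_1(\y,z)=0$ and $R_2(\y,z)=zw$. The tangent cone is $z=R_1(\y,0)=0$, so that $R_1(\y,0)$ is non-singular. We complete the square in $R_1$ and absorb into $w$ the terms of $R_2$ that involve $z$. After scaling, this gives \eqref{eq:X}. If $a$ were zero then $(\mathbf 0:1:0)$ would be a second singular point of $X$. Likewise, a singular point $\y$ of $C$ would produce the singular point $(\y:0:0)$. Thus $C$ is a smooth curve of genus one.

We call $Q_1$ \emph{split} if it vanishes on a two-dimensional subspace of $\QQ^4$. In this case we choose coordinates in which $Q_1$ is a multiple of $y_1y_4-y_2y_3$.

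If $V(\RR)$ is empty then $Q_1(\y)-az^2$ is definite, the singular point is the only real point, and Theorem \ref{th1} is trivial. We assume from now on that $V(\RR)\neq\emptyset$. A non-singular quaternary form over $\QQ_p$ represents every non-zero element. Hence each $V(\QQ_p)$ is non-empty, and so is $V(\QQ)$.

\begin{lemma}\label{lem:lines}
A point $\bu\in V(\QQ)$ belongs to $\cL$ if and only if $\la\bu,\e\ra=0$ for some $[\e]\in C(\QQ)$. Every non-singular point of $X(\QQ)$ with $z=0$ belongs to $\cL$.
\end{lemma}

\begin{proof}
The section $z=0$ is the cone over $C$ with vertex at the singular point, which gives the second part. The line joining $\bu$ to the singular point does not lie in $X$. Hence a rational line in $X$ through $\bu$ meets $z=0$ above some $[\e]\in C(\QQ)$, and the identity $Q_1(\bu+t\e)=a$ gives $\la\bu,\e\ra=0$. Conversely, given such an $\e$, the line $\bu+t\e$ lies in $V$ and $Q_2$ is linear on it.
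\end{proof}

The pairs $(\bu,[\e])\in V\times C$ with $\la\bu,\e\ra=0$ form an irreducible cover of $V$ of degree four, so that $\cL$ is indeed thin.

The gradients of $Q_1$ and $Q_2$ are independent along $C$. This has two consequences for the unit sphere in $\RR^4$.
\begin{itemize}
\item[(R1)] For small $\delta$, the unit vectors with $Q_1,Q_2\ll\delta$ are covered by $O(\delta^{-1})$ balls of radius $O(\delta)$ centred at isotropic unit vectors.
\item[(R2)] For $\delta\ll\eta\ll1$, the isotropic unit vectors with $Q_2\ll\eta$ are covered by $O(\eta\delta^{-2})$ balls of radius $\delta$.
\end{itemize}

We call $p$ \emph{bad} if $p\mid 2a\det Q_1$, or if $Q_1=Q_2=0$ fails to be a smooth curve modulo $p$, or if $\|\cdot\|_p$ is not the standard norm. The other primes are \emph{good}. Let $\Delta$ be the product of the bad primes. At a good prime $C$ is a geometrically irreducible quartic lying in no plane, whence
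\begin{equation}\label{eq:four}
\#\{\ell\in C(\FF_p):\la\ell,\bv\ra=0\}\leq4\qquad(\bv\in\FF_p^4,\ \bv\neq\mathbf 0).
\end{equation}
We will also use N\'eron's estimate (see \cite{Se}), in the weak form that $C(\QQ)$ has $O(B^\ve)$ points of height at most $B$.

\subsection{The function $\rho(g)$}

For $g\in\NN$, let $C(g)$ be the set of primitive solutions of $Q_1\equiv Q_2\equiv0\pmod g$, taken up to multiplication by units. Then $\rho(g)=\#C(g)$ is multiplicative, and $|\rho(p)-p-1|\leq2\sqrt p$ for good $p$. Put
$$
\theta(g)=\prod_{p\mid g}(1+3p^{-1/2}).
$$
Since $C$ is smooth, Hensel's lemma shows that the fibres of the reduction map $C(gh)\to C(g)$ have $O(h\theta(h))$ elements. In particular $\rho(g)\ll g\theta(g)$.

Let $g_0$ be what remains of $g$ when we remove the good primes that divide it exactly once. On comparing Euler products with that of $\zeta(s)$, we obtain
\begin{equation}\label{eq:mean}
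\sum_{g\leq Z}\theta(g)^2g_0^{1/2-\ve}\ll Z,\qquad
\sum_{\substack{g\leq Z\\ h\mid g}}\rho(g)\ll\frac{\theta(h)}{h}Z^2.
\end{equation}
Given a finite set $S$ of primes containing the bad ones, let $\cN_S$ be the set of square-free positive integers with no prime factor in $S$. The same comparison gives
\begin{equation}\label{eq:mean2}
\sum_{\substack{n\leq N\\ n\in\cN_S}}\frac{n}{\rho(n)}\ll N,\qquad
\sum_{\substack{n\leq N\\ n\in\cN_S}}\rho(n)\sim\frac{c_S}{2}N^2,
\end{equation}
where
$$
c_S=\prod_{p\in S}\Big(1-\frac1p\Big)\prod_{p\notin S}\Big(1-\frac1p\Big)\Big(1+\frac{\rho(p)}{p^2}\Big).
$$

\subsection{Local densities}\label{s:dens}

Under the substitution $\y=z\bu$, the Leray measure of the system \eqref{eq:X} becomes $|z|_v\,\d z\,\d\mu_v$. Integrating over $|z|\leq H_\infty(\bu)^{-1}$, or over $|z|_p=H_p(\bu)^{-1}$, gives \eqref{eq:sigma}. Thus $\sigma_\infty$ is the measure of the real solutions of norm at most $1$, and $\sigma_p$ is the measure of the $p$-adic solutions of norm $1$.

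For $t\geq1$ the set $|\bu|_v\asymp t$ has measure $O(t^2)$. Since $C$ is smooth, its subset on which $|Q_2(\bu)|_v\leq T$ has measure $O(T)$. Hence the set $H_v\leq T$ has measure $O(T\log 2T)$, and the integrals \eqref{eq:sigma} converge.

Suppose that $p$ is good. Then $\mu_p(V(\ZZ_p))=1+O(p^{-2})$, and the set $|\bu|_p=p^i$ has measure $O(p^{2i})$. For $1\leq j\leq i$, its subset on which $|Q_2(\bu)|_p\leq p^{2i-j}$ has measure $\rho(p)(p-1)p^{2i-j-2}$. It follows that
\begin{equation}\label{eq:sigp}
\sigma_p=\Big(1-\frac1p\Big)\Big(1+\frac{\rho(p)}{p^2}+O(p^{-2})\Big)=1+O(p^{-3/2}).
\end{equation}
This proves the assertions about $c$ in Theorem \ref{th1}.

\subsection{Lattice points on a quadric}

We call a lattice $\Lambda\subset\RR^4$ \emph{admissible} if $\la\Lambda,\Lambda\ra\subset\ZZ$ and the covolume of $\Lambda$ is at most that of $\ZZ^4$. Its covolume is then $\asymp1$, and it has bounded index in its dual. Let $Y(\Lambda)$ be the reciprocal of the length of a shortest non-zero vector. Then $Y(\Lambda)\gg1$, and a shortest vector is isotropic whenever $Y(\Lambda)>1$.

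We need two uniform bounds. A quadratic polynomial over $\ZZ$ in four variables, with non-singular quadratic part, has $O(U^{2+\ve})$ integer zeros of size at most $U$, uniformly in its coefficients \cite[Lemma 3]{BM}. A non-singular integral binary quadratic form represents a non-zero integer in $O(U^\ve)$ ways, if the coefficients and variables are bounded by $U$. The second bound is classical.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be admissible and put $Y=Y(\Lambda)$. For $U\geq1$ and any integer $M\neq0$, we have
$$
\#\{\bv\in\Lambda:|\bv|\leq U,\ Q_1(\bv)=M\}\ll U^{2+\ve}+(UY)^{1+\ve}.
$$
\end{lemma}

\begin{proof}
If $Y\leq1$ then $\bv$ has coordinates $O(U)$ in a reduced basis, and the first bound above applies.

Suppose that $Y>1$ and let $\e$ be a shortest vector. By transference, the vectors of a reduced basis have length $O(Y)$, and so their products with $\e$ are $O(1)$. Hence $\la\Lambda,\e\ra$ is generated by $\la\f,\e\ra\asymp1$, for some $\f\in\Lambda$ with $|\f|\ll Y$. The binary lattice $\Lambda'=(\Lambda\cap\e^\perp)/\ZZ\e$, with the quotient norm, has covolume $\asymp1$ and first minimum $\gg1/Y$. Moreover $Q_1$ induces a non-singular form on $\Lambda'$.

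Write $\bv=x\f+\bv'$ with $\bv'\in\Lambda\cap\e^\perp$. Then $|x|\leq U/Y$ and $|\bv'|\ll U$. If $x=0$, there are $O((UY)^\ve)$ possible classes for $\bv'$ in $\Lambda'$, each with $O(UY)$ lifts. If $x\neq0$ then $Y\leq U$, and there are $O(U^2+UY)=O(U^2)$ possible classes. In this case $x\mid M-Q_1(\bv')$, and $\bv$ is determined by $x$ and the class of $\bv'$. A class with $Q_1(\bv')\neq M$ allows $O(U^\ve)$ values of $x$. There are $O(U^\ve)$ other classes, each allowing $O(U)$ values of $x$.
\end{proof}

The next result takes account of the size of $Q_2$.

\begin{lemma}\label{lem:lattice2}
Let $\Lambda$ be admissible, let $k\in\NN$ and let $T\gg1$. Then the number of $\bv\in\Lambda$ with
\begin{equation}\label{eq:v}
Q_1(\bv)=4ak^2,\qquad|\bv|\ll kT,\qquad Q_2(\bv)\ll k^2T
\end{equation}
is $O(k^{2+\ve}T^{3/2+\ve}Y(\Lambda)^{1+\ve})$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:lattice} handles the vectors with $|\bv|\ll kT^{2/3}$. Consider a dyadic range $|\bv|\asymp ks$, where $s$ is large and $T^{2/3}\leq s\ll T$. Put $\delta=s^{-1/2}$. Both $Q_1$ and $Q_2$ are $O(\delta)$ at $\bv/|\bv|$. By (R1) this vector is within $O(\delta)$ of one of $O(\delta^{-1})$ isotropic unit vectors $\bxi$.

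Choose an isotropic vector $\bxi'$ of length $O(1)$ with $\la\bxi,\bxi'\ra=1$. Write $\bv=x\bxi+x'\bxi'+\bv''$, with $\bv''$ orthogonal to $\bxi$ and $\bxi'$. Then $|x|\asymp ks$ and $|\bv''|\ll ks\delta$, and the equation $2xx'+Q_1(\bv'')=4ak^2$ gives $x'\ll ks\delta^2$. Let $h$ be the isometry that multiplies $\bxi$ by $\delta$ and $\bxi'$ by $\delta^{-1}$, and that fixes their orthogonal complement. Then $|h\bv|\ll ks\delta$, and $h\Lambda$ is admissible with $Y(h\Lambda)\ll\delta^{-1}Y(\Lambda)$. By Lemma \ref{lem:lattice}, the range contributes
$$
\ll\delta^{-1}\left((ks\delta)^{2+\ve}+(ksY(\Lambda))^{1+\ve}\right)\ll k^{2+\ve}s^{3/2+\ve}Y(\Lambda)^{1+\ve}.
$$
The lemma follows on summing over $s$.
\end{proof}

\section{Preliminary transformation of $N(B)$}\label{s:prelim}

Let $C^\flat(g)$ be the set of $\ell\in C(g)$ that have a representative $\y\in\ZZ^4$ with $g^2\mid Q_1(\y)$. For each such $\ell$ we fix one such representative $\y_\ell$, and define
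\begin{equation}\label{eq:Lambda}
\Lambda_\ell=\ZZ\frac{\y_\ell}{g}+\{\bv\in\ZZ^4:g\mid\la\bv,\y_\ell\ra\},\qquad Y_\ell=Y(\Lambda_\ell).
\end{equation}
The second summand has index at most $g$ in $\ZZ^4$ and index $g$ in $\Lambda_\ell$. Hence $\Lambda_\ell$ is admissible. We also have $g\ZZ^4\subset\Lambda_\ell\subset g^{-1}\ZZ^4$, so that $Y_\ell\ll g$.

Suppose that $\y=\lambda\y_\ell+g\bv$ is another representative of $\ell$ with $g^2\mid Q_1(\y)$. Expanding $Q_1(\y)$ gives $g\mid2\la\bv,\y_\ell\ra$, and so
\begin{equation}\label{eq:in}
2\y/g\in\Lambda_\ell.
\end{equation}
For odd $g$ the same calculation shows that $\Lambda_\ell$ is independent of the choice of $\y_\ell$. In particular, if $n$ is an odd divisor of $g$ and $\ell'$ is the reduction of $\ell$ modulo $n$, then $(g/n)\Lambda_{\ell'}\subset\Lambda_\ell$. Thus
\begin{equation}\label{eq:compare}
Y_{\ell'}\leq(g/n)Y_\ell.
\end{equation}
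If $n$ is square-free and coprime to $\Delta$, then Hensel's lemma gives $C^\flat(n)=C(n)$. In this case \eqref{eq:Lambda} makes sense for every point $\ell$ of the surface $Q_1=0$ modulo $n$, and it defines the Kneser neighbour that appears in Theorem \ref{th2}.

By Lemma \ref{lem:lines}, every point counted by $N(B)$, apart from the singular point, lies in $V(\QQ)$. Write it as $\bu=\y/z$, where $(\y,z)$ is a primitive integer vector and $z>0$. Put
\begin{equation}\label{eq:param}
g=\gcd(z,Q_2(\y)),\qquad k=\frac zg,\qquad T=\frac{B}{k^2g},
\end{equation}
and let $\ell\in C^\flat(g)$ be the class of $\y$. The corresponding point of $X$ is represented by the primitive vector $(k\y,kz,Q_2(\y)/g)$, whose entries are $O(B)$. Hence $T\gg1$, and $\bv=2\y/g$ is a vector of $\Lambda_\ell$ satisfying \eqref{eq:v}. Since $\bu=\bv/(2k)$, Lemma \ref{lem:lattice2} has the following consequence.

\begin{lemma}\label{lem:fibre}
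The number of points counted by $N(B)$ with given $k$, $g$ and $\ell$ is $O(k^{2+\ve}T^{3/2+\ve}Y_\ell^{1+\ve})$.
\end{lemma}

\section{Analysis of $Y_\ell$}\label{s:cusp}

In view of Lemma \ref{lem:fibre} we must show that $Y_\ell$ is rarely large, and we cannot afford to lose even a logarithm of $g$. Fix a shortest vector $\e_\ell$ in each $\Lambda_\ell$.

\begin{lemma}\label{lem:cusp}
Let $Y,Z\geq1$. Consider the pairs $(g,\ell)$ with $g\leq Z$, $\ell\in C^\flat(g)$ and $Y<Y_\ell\leq2Y$. Those with $Q_2(\e_\ell)\neq0$ number $O(Z^2Y^{-4/3})$, and those with $Q_2(\e_\ell)=0$ number $O(Z^2Y^{-1+\ve})$.
\end{lemma}

The proof occupies the rest of this section. We may assume that $Z/2<g\leq Z$ and $Y\ll Z$. Write $\e_\ell=(\alpha/\beta)\e$, where $\e\in\ZZ^4$ is primitive and $\alpha,\beta$ are coprime positive integers. The vector $\e$ is isotropic. The inclusions $g\ZZ^4\subset\Lambda_\ell\subset g^{-1}\ZZ^4$ show that $g=\alpha\beta\gamma$ for some $\gamma\in\NN$.

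Modulo $\ZZ^4$, the vector $\e_\ell$ is a multiple of $\y_\ell/g$ of order $\beta$. Hence $\ell$ reduces to the class of $\e$ modulo $\beta$, and in particular $\beta\mid Q_2(\e)$. Furthermore $\la\e_\ell,\y_\ell/g\ra$ is an integer, so that $\gamma\mid\la\e,\y_\ell\ra$.

Write $\gamma=\gamma_1\gamma_2$, where $\gamma_2$ is the product of those good primes dividing $\gamma$ that divide $g$ exactly once. Then $\gamma_1\mid g_0$. By \eqref{eq:four} and our bound for the fibres of the reduction map, the number of $\ell$ belonging to given $\e,\alpha,\beta,\gamma$ is
\begin{equation}\label{eq:lifts}
\ll(\alpha\gamma)^\ve\alpha\gamma_1.
\end{equation}
Finally we have $\beta\asymp D$ and $|\e|\asymp E$, where
$$
D=\frac{Z}{\alpha\gamma},\qquad E=\frac{D}{\alpha Y},\qquad 1\ll E\leq D.
$$

\begin{lemma}\label{lem:switch}
For given $\alpha$ and $\gamma$, the number of pairs $(\e,\beta)$ that arise in this way, with $Q_2(\e)\neq0$, is $O((\alpha\gamma Y)^\ve E^2)$.
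\end{lemma}

\begin{proof}
We replace $\beta$ by the complementary divisor $d=|Q_2(\e)|/\beta$, which satisfies $d\ll E^2/D\leq E$. Then $\e$ defines a point $\ell'\in C^\flat(d)$, and
$$
Q_2(\e/|\e|)\ll\eta_d,\qquad\text{where }\eta_d=dD/E^2.
$$

Suppose first that $Q_1$ is not split, and fix $d$ and $\ell'$. By \eqref{eq:in}, $2\e/d$ is an isotropic vector of $\Lambda_{\ell'}$ of length $O(E/d)$. If $\bv,\bv'$ are two such vectors, with directions $\bxi,\bxi'$, then
$$
|\la\bv,\bv'\ra|=\tfrac12|\bv||\bv'||Q_1(\bxi-\bxi')|\ll(E/d)^2|\bxi-\bxi'|^2.
$$
If $|\bxi-\bxi'|$ is at most a small multiple of $d/E$, this integer vanishes. Then $\bv$ and $\bv'$ are proportional, since $Q_1$ is not split. By (R2) there are therefore $O(\eta_dE^2/d^2)=O(D/d)$ choices for $\e$. The total is
$$
\ll\sum_{d\ll E^2/D}\rho(d)\frac Dd\ll E^2.
$$

Now suppose that $Q_1$ is split. Then $\e=\bb\otimes\bb'$ for primitive $\bb,\bb'\in\ZZ^2$. We work with dyadic ranges $|\bb|\asymp A$ and $|\bb'|\asymp A'$, so that $AA'\asymp E$. By symmetry we may take $A\leq A'$.

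Every vector of $\bb\otimes\ZZ^2$ is orthogonal to $\y_\ell$ modulo $\beta$. Hence $\Lambda_\ell$ contains $\alpha\gamma(\bb\otimes\ZZ^2)$, as well as $\e_\ell$. Together these generate a plane lattice of covolume $O(\alpha^2\gamma A^2/\beta)$, and Minkowski's theorem gives $|\e_\ell|^2\ll\alpha^2\gamma A^2/\beta$. Since $|\e_\ell|\asymp\alpha AA'/\beta\asymp1/Y$, we deduce that
\begin{equation}\label{eq:ratio}
A'/A\ll\alpha\gamma Y.
\end{equation}
Thus there are $O((\alpha\gamma Y)^\ve)$ ranges, and it suffices to treat one of them.

For given $d$ and $\ell'$, each of $\bb$ and $\bb'$ is confined to a sublattice of $\ZZ^2$ of index $d$. Such a lattice has $O(1+W/d)$ primitive vectors in a disc or sector of area $W$ centred at the origin. Since $C$ contains no line, the binary form $Q_2(\bb\otimes\cdot)$ has norm $\asymp A^2$. Its content is bounded, and is prime to every good prime. For given $\bb$, the vector $\bb'$ therefore lies in one of $O(1)$ sectors of area $O(A'^2\eta_d^{1/2})$. It follows that the integers $d\leq A^2$ contribute
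$$
\ll\sum_{\substack{d\leq A^2\\ d\ll E^2/D}}\rho(d)\frac{A^2}{d}\Big(1+\frac{A'^2\eta_d^{1/2}}{d}\Big)\ll A^4+E^2\ll E^2.
$$

It remains to consider $d>A^2$. We have $d\ll E/(\alpha Y)\ll\gamma A^2$, by \eqref{eq:ratio}, and also $d\ll A'^2$. Let $\rho_\bb(d)$ be the number of zeros of $Q_2(\bb\otimes\cdot)$ in $\PP^1(\ZZ/d\ZZ)$, and let $\nu(d)=\sum_\bb\rho_\bb(d)$. Then $d$ contributes $O(\nu(d)A'^2/d)$. Each $\ell'$ allows $O(1)$ vectors $\bb$, so that
$$
\nu(d)\ll\rho(d)\ll\gamma A^2\theta(d).
$$
For a second bound, remove primes from $d/d_0$ one at a time, stopping as soon as what remains is an integer $d_1\leq A^2$. Write $d=d_0d_1d_2$. All but the last of the primes removed have product $O(\gamma)$, whence $\rho_\bb(d_2)\leq2^{\omega(d_2)}\ll\gamma^\ve$. We also have $\rho_\bb(d_0)\ll d_0^{1/2+\ve}$ and $\sum_\bb\rho_\bb(d_1)\ll\rho(d_1)A^2/d_1$. Therefore
$$
\nu(d)\ll\gamma^\ve d_0^{1/2+\ve}A^2\theta(d).
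$$
Combining the two bounds with weights $4\ve$ and $1-4\ve$ gives $\nu(d)\ll\gamma^{5\ve}A^2\theta(d)d_0^{1/2-\ve}$. By \eqref{eq:mean}, the range $A^2<d\ll\gamma A^2$ contributes $O(\gamma^{6\ve}E^2)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cusp}]
We begin with $Q_2(\e)\neq0$, and fix $\gamma_1$. By \eqref{eq:lifts} and Lemma \ref{lem:switch}, the number of pairs $(g,\ell)$ is
$$
\ll\sum_{\alpha,\gamma_2}(\alpha\gamma Y)^\ve\alpha\gamma_1\frac{Z^2}{\alpha^4\gamma^2Y^2}\ll\frac{Z^2}{\gamma_1^{1-\ve}Y^{2-\ve}}.
$$
On the other hand $g$ is divisible by $\gamma_1^*$, the least multiple of $\gamma_1$ that no good prime divides exactly once. By \eqref{eq:mean} the same number is $O(Z^2\theta(\gamma_1)/\gamma_1^*)$. Combining these bounds with weights $\frac34$ and $\frac14$, we get a total
$$
\ll\frac{Z^2}{Y^{3/2-\ve}}\sum_{\gamma_1}\gamma_1^{-3/4+\ve}(\gamma_1^*)^{-1/4}.
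$$
The series converges, since its Euler factors are $1+O(p^{-5/4+\ve})$. This proves the first assertion.

If $Q_2(\e)=0$, then $[\e]$ is a point of $C(\QQ)$ of height $O(Z)$. For each $g$ there are thus $O(Z^\ve)$ choices for $\e,\alpha,\beta,\gamma$. The inequality $E\gg1$ gives $\alpha^2\gamma\ll Z/Y$, so that $\alpha\gamma_1\ll(g_0Z/Y)^{1/2}$. By \eqref{eq:lifts} and \eqref{eq:mean}, the number of pairs is $O(Z^{3/2+\ve}Y^{-1/2})$. This is $O(Z^2Y^{-1+\ve})$, because $Y\ll Z$.
\end{proof}

\section{Analysis of the neighbours along $C$}\label{s:equi}

\subsection{Hecke operators}

Let $G=\mathrm{SO}(Q_1)$, and give $[G]=G(\QQ)\backslash G(\AA)$ its invariant probability measure. Let $K_p$ be the stabiliser of $\ZZ_p^4$ in $G(\QQ_p)$.

Let $p$ be good and let $\ell$ be a point of the surface $Q_1=0$ over $\FF_p$. Lift $\ell$ to an isotropic vector $\e\in\ZZ_p^4$, and choose an isotropic $\e'\in\ZZ_p^4$ with $\la\e,\e'\ra=1$. Let $t_\ell\in G(\QQ_p)$ send $\e$ to $\e/p$ and $\e'$ to $p\e'$, and fix their orthogonal complement. Then $t_\ell\ZZ_p^4=\Lambda_\ell\otimes\ZZ_p$. Hence $t_\ell K_p$ depends only on $\ell$, and
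\begin{equation}\label{eq:equiv}
\kappa t_\ell K_p=t_{\kappa\ell}K_p\qquad(\kappa\in K_p).
\end{equation}
If $\la\ell,\ell'\ra\neq0$ then $\e'$ can be chosen to lift $\ell'$. All the elements $t_\ell^{\pm1}$ are conjugate under $K_p$, so it follows that
\begin{equation}\label{eq:cartan}
t_\ell^{-1}t_{\ell'}\in K_pt_\ell^2K_p\qquad\text{if }\la\ell,\ell'\ra\neq0.
\end{equation}
Note that $pt_\ell^{\pm1}$ and $p^2t_\ell^2$ are integral matrices of rank one modulo $p$.

For a point $\ell$ modulo a square-free $n$ coprime to $\Delta$, let $t_\ell\in G(\AA)$ be the product of these elements over $p\mid n$. If $f$ is a function on $[G]$ that is right invariant under $K_p$ for each $p\mid n$, we put
$$
A_nf(x)=\frac1{\rho(n)}\sum_{\ell\in C(n)}f(xt_\ell).
$$
We write $T_nf$ for the corresponding average over the whole surface. Both operators are multiplicative in $n$.

To $x\in[G]$ we attach the lattice $L(x)=x_\infty^{-1}(\QQ^4\cap\prod_px_p\ZZ_p^4)$, so that $L(t_\ell)=\Lambda_\ell$. By Mahler's criterion the set
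$$
\Omega_Y=\{x\in[G]:Y(L(x))\leq Y\}
$$
is compact. Let $a_n(Y)$ be the proportion of $\ell\in C(n)$ with $t_\ell\notin\Omega_Y$. Lemma \ref{lem:cusp} gives $\sum_{n\leq N}\rho(n)a_n(Y)\ll N^2Y^{-1/2}$. Applying Cauchy's inequality and \eqref{eq:mean2} on dyadic intervals, we obtain
\begin{equation}\label{eq:tight}
\sum_{\substack{n\leq N\\ n\in\cN_S}}a_n(Y)\ll NY^{-1/4}.
\end{equation}

A \emph{spinor character} of $[G]$ is the composite of the spinor norm with a Hecke character of order at most two. Only finitely many are trivial on a given compact open subgroup $K$ of $G(\AA_{\mathrm f})$. If $K\supset K_p$ for all $p\notin S$, then their number is at most $2^{\#S+1}$. For an integrable function $f$ that is right invariant under such a subgroup, we set
$$
\Pi f=\sum_\chi\Big(\int_{[G]}f\chi\Big)\chi,
$$
the sum being over spinor characters. This is the projection onto the functions invariant under the adelic points of the spin group.

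We need two standard facts. The first is the spectral gap. The spin group is the norm one group of a quaternion algebra over a quadratic \'etale algebra, and $t_\ell^2$ is the image of $\mathrm{diag}(p,p^{-1})$ at all places above $p$. The Jacquet--Langlands correspondence \cite{JL} and the Gelbart--Jacquet bound \cite{GJ} therefore give an absolute constant $\vartheta\in(0,\frac12]$ such that
$$
\int_{[G]}f(xt_\ell^2)\overline{f(x)}\,\d x\ll p^{-2\vartheta}\|f\|_2^2,
$$
whenever $f$ is $K_p$-invariant and $\Pi f=0$ (compare \cite{COU}). Now expand the squares $\|A_pf\|_2^2$ and $\|T_pf\|_2^2$. In each case the proportion of orthogonal pairs $\ell,\ell'$ is $O(1/p)$, and \eqref{eq:cartan} applies to the other pairs. Hence, for such $f$,
\begin{equation}\label{eq:gap}
\|A_pf\|_2+\|T_pf\|_2\ll p^{-\vartheta}\|f\|_2.
\end{equation}

The second fact is Siegel's formula. Let $\phi$ be a continuous function of compact support on $V(\AA)$, invariant under a compact open subgroup of $G(\AA_{\mathrm f})$. Then
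$$
F_\phi(x)=\sum_{\bu\in V(\QQ)}\phi(x^{-1}\bu)
$$
is continuous and integrable on $[G]$, and $\Pi F_\phi$ is the constant
\begin{equation}\label{eq:siegel}
\Pi F_\phi=\int_{V(\AA)}\phi\,\prod_v\d\mu_v.
\end{equation}
Indeed, by Witt's theorem, $\int F_\phi\chi$ unfolds over the stabiliser of a point of $V(\QQ)$, which is a ternary special orthogonal group. For trivial $\chi$ the result is the right hand side, since both groups have Tamagawa number $2$ (see Weil \cite{W}). For non-trivial $\chi$ it is zero, since the spinor norm of a ternary space over $\QQ_p$ is surjective.

We call $f:[G]\to\RR$ \emph{regular} if it is bounded, right invariant under a compact open subgroup of $G(\AA_{\mathrm f})$, and uniformly continuous under right translation by $G(\RR)$. For such $f$, and $n$ composed of primes at which $f$ is $K_p$-invariant, the functions $T_n(f-\Pi f)$ are equicontinuous. They tend to zero in $L^2$ by \eqref{eq:gap}. Therefore
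\begin{equation}\label{eq:hecke}
T_n(f-\Pi f)(x)\to0\qquad(n\to\infty),
\end{equation}
for each fixed $x$. We also put
$$
m(f)=\|\Pi(f^2)\|_\infty^{1/2}.
$$

\subsection{An upper bound}

We now come to the key step. It is crucial that the implied constant in the following result is independent of $f$, $Y$ and $\eta$.

\begin{lemma}\label{lem:key}
Let $f\geq0$ be regular, let $\Omega=\Omega_Y$ and let $\eta>0$. Suppose that the prime $q$ is large enough in terms of $f$, $Y$ and $\eta$, and that $q^{3/5}\leq R\leq q^{4/5}$. Then for every $x\in[G]$ we have
$$
\sum_{R<r\leq2R}A_r(\mathbf 1_\Omega A_qf)(x)\ll(m(f)+\eta)\frac R{\log R}.
$$
\end{lemma}

\begin{proof}
Let $f$ be invariant under $K'=\prod_pK_p'$, where $K_p'=K_p$ for large $p$. Choose a relatively compact open neighbourhood $\mathscr B$ of $1$ in $G(\RR)$, such that right translation by $\mathscr B$ changes $f$ by at most $\eta$. Cover $\Omega$ by finitely many sets $G(\QQ)\xi_j\mathscr BK'$, for $1\leq j\leq J$. We may assume that $K'_p=K_p$ and $\xi_{j,p}\in K_p$ for every $j$ and every $p>R$.

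Lift $x$ to $G(\AA)$. Consider the pairs $(r,\ell)$ with $R<r\leq2R$, $\ell\in C(r)$ and $xt_\ell\in\Omega$. There are $O(R^2/\log R)$ of them. For each one we fix a decomposition
$$
xt_\ell=\gamma\xi_jb\kappa,\qquad\gamma\in G(\QQ),\quad b\in\mathscr B,\quad\kappa\in K'.
$$
Let $\mathscr P_j$ be the set of pairs with a given $j$, and put $M_j=\#\mathscr P_j$. We call the reduction $\bar\kappa\in G(\FF_q)$ of $\kappa_q$ the \emph{frame} of the pair. By \eqref{eq:equiv},
\begin{equation}\label{eq:frame}
A_qf(xt_\ell)\leq\eta+\frac1{\rho(q)}\sum_{y\in\bar\kappa C(\FF_q)}f(\xi_jt_y).
\end{equation}

We claim that at most four pairs in $\mathscr P_j$ can share a frame. Suppose that $(r,\ell)$ and $(r',\ell')$ do so. Eliminating $x$, we find that the rational matrix $\delta=\gamma^{-1}\gamma'$ satisfies
$$
\delta=\xi_jb\kappa\,t_\ell^{-1}t_{\ell'}\,\kappa'^{-1}b'^{-1}\xi_j^{-1}.
$$
We read this identity place by place. The entries of $\delta^{\pm1}$ are bounded in terms of $\xi_j$ and $\mathscr B$. Their denominators divide $Wrr'$, for an integer $W$ prime to $q$ that depends only on $\xi_j$ and $K'$. Since the frames agree, $\delta\equiv1\pmod q$. Hence
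$$
Wrr'(\delta+\delta^{-1}-2)=Wrr'(\delta-1)^2\delta^{-1}
$$
is an integer matrix divisible by $q^2$. Its entries are $O_{f,Y,\eta}(R^2)$, and $R^2\leq q^{8/5}$. So it vanishes once $q$ is large.

Now $\delta^{-1}$ is the adjoint of $\delta$, so we have shown that $\delta-1$ is skew-adjoint. A skew-adjoint matrix over $\FF_r$ has even rank. If $r\neq r'$, then $r(\delta-1)\equiv r\delta\pmod r$ has rank one, which is impossible. If $r=r'$ and $\la\ell,\ell'\ra\neq0$, then \eqref{eq:cartan} shows that $r^2(\delta-1)$ has rank one modulo $r$, which is again impossible. Thus $r=r'$ and $\la\ell,\ell'\ra=0$, and the claim follows from \eqref{eq:four}.

An element of $G(\FF_q)$ that stabilises $C$ is determined, up to sign, by the automorphism it induces on $C$. This automorphism preserves the hyperplane class, and a curve of genus one has $O(1)$ automorphisms preserving a given class of degree four. Hence any curve occurs as $\bar\kappa C$ for only $O(1)$ pairs in $\mathscr P_j$. Distinct translates of $C$ are irreducible curves of bidegree $(2,2)$ on the surface, and so they meet in at most eight points. Let $\nu_j(y)$ be the number of pairs in $\mathscr P_j$ for which $y\in\bar\kappa C(\FF_q)$. We conclude that
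$$
\sum_y\nu_j(y)^2\ll M_j^2+qM_j,
$$
where $y$ runs over the $O(q^2)$ points of the surface over $\FF_q$. On the other hand, \eqref{eq:hecke} applied to $f^2$ gives
$$
\sum_yf(\xi_jt_y)^2\ll q^2T_q(f^2)(\xi_j)\ll q^2(m(f)+\eta)^2,
$$
for large $q$. Cauchy's inequality and \eqref{eq:frame} now yield
\begin{align*}
\sum_j\sum_{(r,\ell)\in\mathscr P_j}A_qf(xt_\ell)
&\ll(m(f)+\eta)\sum_j\big(M_j+\sqrt{qM_j}\big)\\
&\ll(m(f)+\eta)\Big(\frac{R^2}{\log R}+R\sqrt{qJ}\Big).
\end{align*}
Since $R\geq q^{3/5}$, the first term dominates for large $q$. The lemma follows, because $\rho(r)\asymp R$.
\end{proof}

\begin{lemma}\label{lem:dom}
Let $f\geq0$ be regular, and $K_p$-invariant for all $p\notin S$. Then
$$
\limsup_{N\to\infty}\frac1N\sum_{\substack{n\leq N\\ n\in\cN_S}}A_nf(1)\ll m(f),
$$
where the implied constant is independent of $f$ and $S$.
\end{lemma}

\begin{proof}
Let $\eta>0$. For large $P$, let $\omega_P(n)$ be the number of pairs of primes
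$$
P^3<r\leq P^{16/5},\qquad P^4<q\leq P^5,
$$
for which $qr\mid n$. We first show that, for all sufficiently large $P$,
\begin{equation}\label{eq:weighted}
\limsup_{N\to\infty}\frac1N\sum_{\substack{n\leq N\\ n\in\cN_S}}\omega_P(n)A_nf(1)\ll m(f)+\eta.
\end{equation}
If $n=hqr$ and $\Omega=\Omega_Y$, then
$$
A_nf(1)\leq A_hA_r(\mathbf 1_\Omega A_qf)(1)+\|f\|_\infty a_{hr}(Y).
$$
We have $\sum_q1/q\ll1$, and the number of primes $r$ dividing an integer has mean square $O(1)$. By Cauchy's inequality and \eqref{eq:tight}, the second term contributes $O(\|f\|_\infty Y^{-1/8})$ to \eqref{eq:weighted}. We fix $Y$ so that this is $O(\eta)$. For the first term we split $r$ into $O(\log P)$ intervals $(R,2R]$, each with $q^{3/5}\leq R\leq q^{4/5}$. There are at most $N/(qR)$ values of $h$. By Lemma \ref{lem:key}, the contribution to \eqref{eq:weighted} is
$$
\ll\sum_q\sum_R\frac{m(f)+\eta}{q\log R}\ll m(f)+\eta.
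$$
This proves \eqref{eq:weighted}.

Now take $P_1$ large and put $P_{i+1}=P_i^2$. The periodic functions $\omega_{P_i}$ involve disjoint sets of primes, so they are independent. Each has mean $\gg1$ and variance $O(1)$. By Chebyshev's inequality we have $\sum_{i\leq I}\omega_{P_i}(n)\gg I$ outside a set of density $O(1/I)$. The upper limit in the lemma is therefore $O(m(f)+\eta+\|f\|_\infty/I)$. We let $I\to\infty$ and $\eta\to0$.
\end{proof}

\subsection{Equidistribution}

A third prime now supplies the cancellation.

\begin{lemma}\label{lem:equi}
Let $F:[G]\to\RR$ be continuous and of compact support. Assume that it is right invariant under a compact open subgroup $K$ of $G(\AA_{\mathrm f})$ that contains $K_p$ for all $p\notin S$. Then
$$
\sum_{\substack{n\leq N\\ n\in\cN_S}}|A_n(F-\Pi F)(1)|=o(N).
$$
\end{lemma}

\begin{proof}
Put $F'=F-\Pi F$. For $p\notin S$ the function $f_p=|A_pF'|$ is regular, and it is $K_{p'}$-invariant for all $p'\notin S\cup\{p\}$. At most $2^{\#S+2}$ characters occur in $\Pi(f_p^2)$. Hence \eqref{eq:gap} gives
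$$
m(f_p)\ll_S\|f_p\|_2\ll_{S,F}p^{-\vartheta}.
$$
Since $|A_{pn}F'(1)|\leq A_nf_p(1)$, Lemma \ref{lem:dom} shows that
$$
\limsup_{N\to\infty}\frac1N\sum_{\substack{n\leq N,\ n\in\cN_S\\ p\mid n}}|A_nF'(1)|\ll_{S,F}p^{-1-\vartheta}.
$$
The sum of the right hand side over $P<p\leq P'$ is $O(P^{-\vartheta})$. The integers with no prime factor in this range have density tending to $0$ as $P'\to\infty$, and $F'$ is bounded. We let $P'\to\infty$ and then $P\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Apply Lemma \ref{lem:equi} and \eqref{eq:hecke} to $F(x)=f(L(x))$, with $S$ the set of bad primes. For given $n$ all the $t_\ell$ have the same spinor norm, so that $A_n\Pi F=T_n\Pi F$. Thus $|A_nF(1)-T_nF(1)|$ has mean value zero, as required.
\end{proof}

\section{Proof of Theorem \ref{th1}: initial steps}

Our first task is to show that the parameters in \eqref{eq:param} are bounded for most points.

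\begin{lemma}\label{lem:tail}
We have $N(B)\ll B^2$. For $R\geq1$, the points counted by $N(B)$ with $\max\{k,T,Y_\ell\}>R$ number $O(B^2R^{-1/8})$.
\end{lemma}

\begin{proof}
Fix $k$, and restrict $T$ and $Y_\ell$ to dyadic ranges, with $Y_\ell\asymp Y$. Then $g\asymp B/(k^2T)$. Suppose that $Y_\ell>1$ and $Q_2(\e_\ell)=0$. Since our point is not in $\cL$, Lemma \ref{lem:lines} shows that the integer $\la\bv,\e_\ell\ra$ is non-zero, where $\bv=2\y/g$. This forces $Y\ll kT$. By Lemmas \ref{lem:fibre} and \ref{lem:cusp}, with \eqref{eq:mean} in place of the latter when $Y_\ell\leq1$, the number of points is
$$
\ll k^{2+\ve}T^{3/2+\ve}Y^{1+\ve}\Big(\frac B{k^2T}\Big)^2\Big(Y^{-4/3}+Y^{-1+\ve}\Big(\frac{kT}Y\Big)^{1/6}\Big)\ll\frac{B^2}{k^{3/2}T^{1/4}Y^{1/8}}.
$$
Both assertions follow on summing over $k$ and over dyadic $T,Y\gg1$.
\end{proof}

Given $S$, we factorise the height of $\bu\in V(\QQ)$ as $H(\bu)=H_S(\bu)n(\bu)$, where
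$$
H_S(\bu)=H_\infty(\bu)\prod_{p\in S}H_p(\bu),\qquad n(\bu)=\prod_{p\notin S}H_p(\bu).
$$
In the notation of \eqref{eq:param}, $n(\bu)$ is the part of $k^2g$ prime to $S$.

Let $p\notin S$. A vector of $\Lambda_\ell\otimes\ZZ_p$ is either integral and orthogonal to $\ell$ modulo $p$, or else of the form $\y/p$ with $\y$ in the class $\ell$. By \eqref{eq:four} and \eqref{eq:in}, we therefore have
\begin{equation}\label{eq:local}
\#\{\ell\in C(p):\bu\in\Lambda_\ell\otimes\ZZ_p\}
\begin{cases}
\leq4,&\text{if $H_p(\bu)=1$,}\\
=1,&\text{if $H_p(\bu)=p$,}\\
=0,&\text{otherwise.}
\end{cases}
\end{equation}
When $n(\bu)$ is square-free, we write $\ell(\bu)\in C(n(\bu))$ for the class of $\y$.

\begin{lemma}\label{lem:tame}
Let $\eta>0$. There exist $P\geq\max\{\Delta,\eta^{-1}\}$ and $R'\geq1$ with the following property. If $S$ is the set of primes up to $P$, then all but $O(\eta B^2+1)$ of the points counted by $N(B)$ satisfy
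$$
n(\bu)\in\cN_S,\qquad H_S(\bu)\leq R',\qquad Y_{\ell(\bu)}\leq R'.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tail} we may assume that $k,T,Y_\ell\leq R$, where $R=\eta^{-8}$. Each pair $(g,\ell)$ then accounts for $O_R(1)$ points, and $g\ll B$. By \eqref{eq:mean} we can choose $P\geq R$ so large that only $O(\eta B^2)$ points have $p^2\mid g$ for some $p>P$. We can then choose $P'$ so large that only $O(\eta B^2)$ points have the $S$-part of $g$ exceeding $P'$.

For the remaining points, $n(\bu)$ is the part of $g$ prime to $S$, and it is square-free. Moreover $H_S(\bu)\leq B/n(\bu)\leq R^3P'$, and $Y_{\ell(\bu)}\leq RP'$ by \eqref{eq:compare}.
\end{proof}

\section{Proof of Theorem \ref{th1}: conclusion}

Fix a small $\eta>0$, and let $P,S,R'$ be as in Lemma \ref{lem:tame}. Write $V_S=V(\RR)\times\prod_{p\in S}V(\QQ_p)$, with product measure $\mu_S$. We choose three continuous functions of compact support, each taking values in $[0,1]$.

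The first is a function $W$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ beyond $1+\eta$. The second is a function $\phi$ on $V_S$, locally constant in the $p$-adic variables, such that $\phi=1$ wherever $H_S\leq R'$ and
\begin{equation}\label{eq:phi}
\int_{V_S}\phi H_S^{-2}\,\d\mu_S\geq(1-\eta)\int_{V_S}H_S^{-2}\,\d\mu_S.
\end{equation}
For $\tau\geq0$, let $F_\tau$ be the function on $[G]$ attached, as in \eqref{eq:siegel}, to
$$
W(\tau H_S)\phi\otimes\prod_{p\notin S}\mathbf 1_{V(\ZZ_p)}.
$$
These functions are invariant under a common subgroup $K$ as in Lemma \ref{lem:equi}. They satisfy $0\leq F_\tau\leq F_0$, and they vanish unless $\tau\ll1$, since $H_S\gg1$.

The third is a $K$-invariant function $\psi$ on $[G]$, equal to $1$ on $\Omega_{R'}$. Since $F_0$ is integrable, we can also arrange that
\begin{equation}\label{eq:psi}
\|\Pi(\psi F_\tau)-\Pi F_\tau\|_\infty\leq\eta\qquad(\tau\geq0).
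\end{equation}

We now evaluate the sum
$$
M(B)=\sum_{n\in\cN_S}\sum_{\ell\in C(n)}\psi(t_\ell)F_{n/B}(t_\ell)
$$
in two ways. In both of the following results the constant implied by $O(\eta)$ is independent of the choices just made.

\begin{lemma}\label{lem:main}
For large $B$ we have $M(B)=(c+O(\eta))B^2$.
\end{lemma}

\begin{proof}
The map $\tau\mapsto\psi F_\tau$ is continuous for the supremum norm. Hence these functions can be uniformly approximated by finitely many of them, to which we apply Lemma \ref{lem:equi}. The weight $\rho(n)$ is handled by Cauchy's inequality, since $\sum_{n\leq N}\rho(n)^2\ll N^3$. This gives
$$
M(B)=\sum_{n\in\cN_S}\rho(n)A_n\Pi(\psi F_{n/B})(1)+o(B^2).
$$
By \eqref{eq:psi}, \eqref{eq:siegel} and \eqref{eq:mean2}, it follows that
\begin{align*}
\frac{M(B)}{B^2}&=c_S\prod_{p\notin S}\mu_p(V(\ZZ_p))\int_0^\infty\int_{V_S}W(\tau H_S)\phi\,\d\mu_S\,\tau\,\d\tau+O(\eta)\\
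&=c_S\prod_{p\notin S}\mu_p(V(\ZZ_p))\int_0^\infty W(t)t\,\d t\int_{V_S}\phi H_S^{-2}\,\d\mu_S+O(\eta).
\end{align*}
The integral over $t$ is $\frac12+O(\eta)$. Furthermore, \eqref{eq:sigp} shows that
$$
c_S\prod_{p\notin S}\mu_p(V(\ZZ_p))=(1+O(P^{-1}))\prod_{p\in S}\Big(1-\frac1p\Big)\prod_{p\notin S}\sigma_p.
$$
The lemma now follows from \eqref{eq:phi} and \eqref{eq:sigma}.
\end{proof}

\begin{lemma}\label{lem:compare}
For large $B$ we have
$$
N(B)-O(\eta B^2)\leq M(B)\leq N((1+\eta)B)+O(\eta B^2).
$$
\end{lemma}

\begin{proof}
The sum $M(B)$ runs over triples $(n,\ell,\bu)$, where $\bu\in V(\QQ)$ lies in $\Lambda_\ell\otimes\ZZ_p$ for every $p\notin S$. Such a triple has weight
$$
\psi(t_\ell)\phi(\bu)W(nH_S(\bu)/B).
$$
Each point with the three properties in Lemma \ref{lem:tame} provides a triple $(n(\bu),\ell(\bu),\bu)$ of weight $1$. This gives the lower bound.

For the upper bound, \eqref{eq:local} shows that every triple has $n=n(\bu)d$ for some $d\in\cN_S$. Given $\bu$ and $d$, there are at most $4^{\omega(d)}$ choices for $\ell$. The weight vanishes unless $dH(\bu)\leq(1+\eta)B$. Hence the triples with $\bu\notin\cL$ contribute at most
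$$
N((1+\eta)B)+\sum_{\substack{d\in\cN_S\\ d>1}}4^{\omega(d)}N(2B/d).
$$
By Lemma \ref{lem:tail} the last sum is $O(B^2/P)=O(\eta B^2)$.

It remains to bound the triples of non-zero weight with $\bu\in\cL$. Here the implied constants may depend on all our choices. Put $n'=n(\bu)$ and $\ell'=\ell(\bu)$. By Lemma \ref{lem:lines} there is a primitive vector $\e$ with $[\e]\in C(\QQ)$ and $\la\bu,\e\ra=0$. It has height $O(B^{O(1)})$, since it is one of the four points in which $C$ meets a plane of height $O(B)$. So there are $O(B^\ve)$ possibilities for $\e$ in all. The point $\ell'$ is orthogonal to $\e$ modulo $n'$, and so \eqref{eq:four} leaves $O(B^\ve)$ choices for $\ell'$, for each $n'$.

Since $\bu$ lies in the support of $\phi$, a fixed multiple of $\bu$ is a bounded vector of $\Lambda_{\ell'}$. By Lemma \ref{lem:lattice} there are $O(Y_{\ell'}^{1+\ve})$ choices for $\bu$. We have $Y_{\ell'}\ll n'$. We also have $Y_{\ell'}\ll d$, by \eqref{eq:compare}, because $\psi(t_\ell)\neq0$. These triples therefore contribute
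$$
\ll B^\ve\sum_{n'd\ll B}\min\{n',d\}\ll B^{3/2+\ve},
$$
which is negligible.
\end{proof}

Lemmas \ref{lem:main} and \ref{lem:compare} show that the upper and lower limits of $N(B)/B^2$ are both $c+O(\eta)$. Since $\eta$ was arbitrary, this completes the proof of Theorem \ref{th1}.

\end{document}
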